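\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tM}{\tilde{\mathcal{M}}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\bw}{\mathbf{w}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\lev}{lev}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\imb}{imb}
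\DeclareMathOperator{\tp}{top}
\DeclareMathOperator{\Ex}{Ex}

\title{Maximal operators and unions of copies of integer Cantor sets}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\mu$ be a self-similar measure on $\RR$ with an integer base, integer digits and a rational centre, such as the middle-third Cantor measure. We prove that the maximal operator over the dilates of $\mu$ by $1\le t\le 2$ is bounded on $L^p(\RR)$ for all large $p$. There is no loss of derivatives, and we assume neither Fourier decay nor a lower bound on the dimension. It follows that a set containing a scaled copy of the support of $\mu$ around each point of a set of positive measure has positive measure.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The Cantor measures}

\begin{definition}
Let $b_0\ge2$ be an integer and $c_0\in\mathbb Q$. Let $\omega_1,\omega_2,\dots$ be independent copies of a non-constant random variable taking finitely many integer values. The distribution $\mu$ of
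$$c_0+\sum_{k\ge1}\omega_kb_0^{-k}$$
is an \emph{integer Cantor measure}. We denote its support by $E$.
\end{definition}

The middle-third Cantor measure is of this form, whether it is placed on $[0,1]$, on $[1,2]$ or on $[-\frac12,\frac12]$. So are all missing-digit measures, including the self-similar $\Lambda(p)$ Cantor measures of {\L}aba \cite{La}. The dimension of $E$ can be arbitrarily small, and in these examples $\widehat\mu$ does not tend to $0$ at infinity.

\subsection{Main result}
Define the averages and the restricted maximal operator by
$$\cA_tf(x)=\int f(x+ty)\,d\mu(y),\qquad \tM f=\sup_{1\le t\le2}\cA_t|f| .$$

\begin{theorem}\label{main}
For every integer Cantor measure $\mu$ there is a $p_0<\infty$ such that, for all $p>p_0$,
$$\|\tM f\|_{L^p(\RR)}\le C_{\mu,p}\|f\|_{L^p(\RR)},\qquad f\in C_c(\RR).$$
\end{theorem}

By scaling, $[1,2]$ can be replaced by any compact subinterval of $(0,\infty)$. We do not prove the same bound for the supremum over all $t>0$, which is what the differentiation problem for $\mu$ would require. Our $p_0$ is very large and is presumably far from optimal.

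\subsection{A geometric corollary}

\begin{corollary}\label{geom}
Let $\mu$ be an integer Cantor measure, and let $X\subset\RR$ have Lebesgue measure $0$. Then for almost every $x$,
$$\mu\{y:\ x+ty\in X\}=0\quad\text{for all } t\neq0 .$$
In particular, if a measurable set contains a copy $x+t(x)E$, $t(x)\ne0$, for every $x$ in a set of positive measure, then it has positive measure.
\end{corollary}

Indeed, take decreasing open sets $U_n\supset X$ with $|U_n|\to0$. Theorem \ref{main} extends to $\one_{U_n}$ by monotone convergence, so $\tM\one_{U_n}\to0$ almost everywhere. This covers $1\le t\le2$. Countably many rescalings and a reflection cover all $t\ne0$.

\subsection{Literature overview}
The models for these statements are the spherical and circular maximal theorems of Stein \cite{St} and Bourgain \cite{Bo}, and the circle packing theorem of Bourgain and Marstrand \cite{Ma}. The general theorem of Rubio de Francia \cite{RdF} requires more Fourier decay than a singular measure on $\RR$ can have. Answering a question of Aversa and Preiss, {\L}aba and Pramanik \cite{LP} constructed random Cantor measures whose maximal operators are bounded on $L^p(\RR)$. Shmerkin and Suomala \cite{SS} improved the exponents and the range of dimensions.

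For the self-similar measures considered here, {\L}aba \cite{La} used decoupling to prove maximal estimates with a small loss of derivatives, when the base is large and the digits form a $\Lambda(p)$ set. She left open the $L^p$ estimate and the positive measure statement in Corollary \ref{geom}. Brokering Pinilla, Iosevich and Krause \cite{BIK} proved differentiation theorems along the scales $t=b_0^{-k}$.

For the middle-third set centred at the origin, the question answered by Corollary \ref{geom} is stated in Keleti's survey \cite[Section 3]{Ke}. That survey also reports examples of M\'ath\'e showing that the conclusion fails for some other Cantor sets. Hochman \cite{Ho} proved that the union of the copies has larger dimension than the middle-third set. The recent projection theorem of Cohen, Shmerkin, Wang and Zakharov \cite{CSWZ}, which builds on work of Orponen and Shmerkin \cite{OS}, implies that a closed set containing such a union has dimension $1$. These are statements about dimension, and we do not use them.

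\subsection{Outline of proof}
We induct on the number $K$ of dilations. The difficulty is that $\widehat\mu(t\xi)$ is large whenever $t\xi$ has few nonzero digits, wherever those digits are located. Thus a single frequency can interact with unboundedly many $t$, and estimates that sum over $t$ must lose. We therefore group the dilations into \emph{families}
$$\{b^{a_1}u_1+\dots+b^{a_m}u_m\},$$
where $b$ is a power of $b_0$, the $u_i$ are fixed and the integers $a_i$ vary. Section \ref{s:fam} shows that one family behaves almost like one dilation.

The main step, in Section \ref{s:band}, concerns a function $f$ with frequencies in a narrow band. We show that, outside of $K^{C/l^3}$ families with $m\le2l$, and up to small errors, $|\cA_tf|$ is smaller than the corresponding positive average by a factor $e^{-cl}$. To do this we read the digits of $t$ in blocks, applying a few of the convolution factors of $\cA_t$ as we go. Each block ends at a digit that few other dilations share. Either the corresponding factor produces cancellation, and its position becomes a new parameter $a_i$, or its position is tied to an old parameter, and many dilations are eliminated. Blocks without cancellation are controlled by the counting estimate of Section \ref{s:count}, which takes the place of the iterated decoupling in \cite{La}.

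In Section \ref{s:end} we sum over the bands. The terms carrying the factor $e^{-cl}$ are absorbed into the left side of the maximal inequality, and the families are replaced by $K^{1/2}$ representatives.

\section{Initial reductions}

\subsection{Notation}
Constants $C,c>0$, and those implicit in $\lesssim$ and $O(\cdot)$, depend only on $\mu$ and may change from line to line. We write $e(x)=e^{2\pi ix}$, $\|x\|=\dist(x,\ZZ)$ and $\tau_hg(x)=g(x+h)$. The circle $\TT_\lambda=\RR/\lambda\ZZ$ carries the uniform probability measure, and $\TT=\TT_1$. The Hardy--Littlewood maximal operator is $M_{HL}$.

\subsection{Reduction to the circle}

\begin{lemma}\label{circle}
Suppose that $\|\max_{t\in\cT}|\cA_tf|\|_{L^2(\TT)}\lesssim\|f\|_{L^{p_0}(\TT)}$, uniformly over finite sets $\cT\subset[1,2]$. Then Theorem \ref{main} holds.
\end{lemma}

\begin{proof}
We use Sawyer's argument \cite{Sa}. Let $f\ge0$, and suppose that $\Omega=\{\max_t\cA_tf>1\}$ has positive measure. Some $n=\lceil1/|\Omega|\rceil$ translates of $\Omega$ cover half of $\TT$. The hypothesis, applied to the maximum of the corresponding translates of $f$, gives $1\lesssim n\|f\|_{p_0}^{p_0}$. This is a weak type $(p_0,p_0)$ estimate. Interpolate with $L^\infty$, and pass to $\RR$ by cutting $f$ into pieces supported on unit intervals.
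\end{proof}

\subsection{Splitting the digits}
After changing $c_0$ and rescaling, we may assume that the differences of the values of $\omega_1$ generate $\ZZ$. Choose a large $k$ such that $b=b_0^k$ satisfies $\zeta:=c_0b(b-1)\in\ZZ$. Then $c_0=\zeta\sum_{j\ge2}b^{-j}$; this is our only use of the rationality of $c_0$. Put
$$d=b_0\omega_{k-1},\qquad d'=\zeta+\sum_{i\le k,\ i\ne k-1}b_0^{k-i}\omega_i .$$
These are independent, the differences of the values of $d'$ generate $\ZZ$, and $d_*=\max|d|$ does not depend on $k$. We fix $b$ large in terms of $d_*$. With $s$ ranging over integers,
$$\cA_t=O_t\prod_{s<0}B(b^st),\qquad B(h)=\EE\,\tau_{dh},\qquad O_t=\tau_{-\zeta t/b}\prod_{s<0}\EE\,\tau_{d'b^st}.$$
We call $s$ the \emph{position} of a factor. Let $c_*=1/(100d_*)$, and let $\lev(y)$ be the largest integer $j$ with $b^j|y|\le c_*$, where $\lev(0)=\infty$.

\subsection{Parameters}
Let $l_0$ be a large constant, let $l\ge l_0$ be an integer, and let $K=e^R$ with $R\ge l^{30}$. Set
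$$D=K^{1/l^5},\qquad D_1=\lceil K^{1/l^{14}}\rceil,\qquad \eps=K^{-1/l^{19}},\qquad N=7l^5 .$$
The letter $L$ stands for any quantity of the form $K^{C/l^{11}}$. Note that $R^{Cl^7}$ is smaller than any fixed positive power of $1/\eps$ once $l_0$ is large. We will also use the very weak average
$$P(h)=(1-\eps^7)I+\frac{\eps^7}{4d_*+1}\sum_{|k|\le2d_*}\tau_{kh}.$$
Part (b) of the next lemma lets us insert such factors at little cost.

\begin{lemma}\label{outer}
(a) There is an $r_0>2$ such that $\|O_t\|_{L^2(\TT_\lambda)\to L^{r_0}(\TT_\lambda)}\lesssim1$ for $\lambda/2\le t\le3\lambda$.

(b) Let $|\rho'|\le\rho\le1$ on $\TT_\lambda$, with $\|\rho\|_1\ge K^{-2}$. Let $s_1\le0$, and let $Z$ be the random variable with $\EE\tau_Z=\prod_{s<s_1}P(b^st)$. Then
$\EE\|(\tau_Z-I)O_t^*\rho'\|_1\le\eps^3\|\rho\|_1$.
\end{lemma}

\begin{proof}
Part (a) is the argument of \cite{Ob}, \cite{BJJ}; see also \cite{Ch}. Convolution with the law of $d'$ on $\ZZ/b\ZZ$ has norm less than $1$ on the mean zero functions in $L^2$. By a Taylor expansion near the constants and compactness elsewhere, it is a contraction from $L^2$ to $L^{r_0}$ for some $r_0>2$. Let $\nu$ be the law of $\sum_{k\geq 1} d'_kb^{-k}$. Apply this contraction and Minkowski's inequality in the leading digit of $x\in\TT$; a carry only translates that digit. We get $\|f*\nu\|_{r_0}\le\|f_1*\nu\|_{r_0}$, where $f_1(x)^2=b^{-1}\sum_{i=0}^{b-1}|f((i+x)/b)|^2$. Iterating, $\|f*\nu\|_{r_0}\le\|f\|_2$ for continuous $f$ on $\TT$. Localization and scaling give (a).

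In (b) we may assume that $\rho\le\rho'\le3\rho$, by taking linear combinations. Apply the factors of $O_t^*$ to $\rho'$ one at a time. The entropy $\int u\log u$ of the current function $u$ decreases, by $O(R)\|\rho\|_1$ in total. The Jensen--Shannon divergence dominates the squared Hellinger distance, so the decrease at position $s$ is $\gtrsim\|(\tau_{kb^st}-I)\sqrt u\|_2^2$ for each difference $k$ of values of $d'$. By convexity, further averaging of $u$ does not increase this quantity. These $k$ generate $\ZZ$, so $F=(O_t^*\rho')^{1/2}$ satisfies
$$\sum_{s<0}\|(\tau_{b^st}-I)F\|_2^2\lesssim R\|\rho\|_1 .$$
By Plancherel, $\EE\|(\tau_Z-I)F\|_2^2\lesssim\eps^7R\|\rho\|_1$. Now use Cauchy--Schwarz.
\end{proof}

We define $r>2$ by $1/r=1/4+1/(2r_0)$.

\section{Localization estimates for families}\label{s:fam}

\subsection{Families and boxes}
Let $m\le2l$ and $\bu\in\RR^m$, and let $A\subset\ZZ^m$ have at most $K$ elements. We write $\bu(a)=\sum_ib^{a_i}u_i$ and call $\{\bu(a):a\in A\}$ a \emph{family}. Given $a$, the position $s$ corresponds to the \emph{level} $s+a_i$ of the index $i$.

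Each index $i$ may carry a set of at most $D_1^3$ levels, called \emph{marks}. We require that, for each $a\in A$, all marks occupy distinct negative positions. Let $\varphi$, and one function $\varphi_{i,j}$ for each mark $j$ of each index $i$, be $1$-periodic, $C$-Lipschitz, bounded by $1$ and equal to $1$ at $0$. Assume that $|\varphi(x)|\le1-c\eps^7\|x\|^2$. Let $T_a$ be the Fourier multiplier with symbol
$$\prod_{s<0}\varphi_s(b^s\bu(a)\xi),$$
where $\varphi_s=\varphi_{i,j}$ if $s$ is the position of that mark, and $\varphi_s=\varphi$ otherwise. For a set $\beta$ of indices, define $T_a^\beta$ in the same way, using only the indices in $\beta$ and their marks. For a partition $\pi$ of the indices, put $T_a^\pi=\prod_{\beta\in\pi}T_a^\beta$. Probabilistically, $T_a^\pi$ gives each block of $\pi$ its own independent digits.

The operators $\cA_{\bu(a)}$ have this form, and they still do if the factors $B$ at marked positions $s\le-2$ are deleted. To account for $\tau_{-\zeta t/b}$, add an index with $u_i=a_i=0$ and the single mark $-1$.

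Each of the at most $m^2$ linear forms $a_i$ and $a_i-a_{i'}$ takes at most $K$ values on $A$. List these values in increasing order and group the list into dyadic intervals of all lengths. A \emph{box} is a nonempty subset of $A$ obtained by confining each form to one dyadic interval. As in the Rademacher--Menshov argument:
\begin{itemize}
\item each $a$ lies in at most $(CR)^{m^2}$ boxes;
\item given $n\geq 1$ thresholds, $A$ can be partitioned into at most $(CRn)^{m^2}$ boxes, on each of which every form compares in a fixed way ($<$, $=$ or $>$) with every threshold.
\end{itemize}
In particular, given $n$ boxes, there is a partition into at most $(CRm^2n)^{m^2}$ boxes, each contained in or disjoint from each given box. A box is \emph{linked} (for $\pi$) if $a_i-a_{i'}$ is constant on it for some $i,i'$ in different blocks of $\pi$.

\begin{lemma}\label{symbol}
For each $\pi$ and $\xi$, the set $A$ can be partitioned into at most $L$ boxes with the following properties. On each box, the symbols of $T_a$ and $T_a^\pi$ at $\xi$ vary by at most $K^{-2}$. On each unlinked box, they differ by at most $K^{-2}$.
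\end{lemma}

\begin{proof}
A \emph{cluster} is a set $\beta$ of indices together with fixed values of the differences $a_i-a_{i'}$, $i,i'\in\beta$. We measure its levels by its smallest index. Its phase $x_\beta=b^s\xi\sum_{i\in\beta}b^{a_i}u_i$ depends only on the level, and is multiplied by $b$ from one level to the next. Call a level \emph{active} if it is marked by an index of $\beta$ or if $\|x_\beta\|\ge K^{-4}$.

We have $\|bx\|=b\|x\|$ when $\|x\|\le1/(2b)$. Hence the sum of $\|x_\beta\|$ over a run of inactive levels is at most $2K^{-4}$. Also, each unmarked active level is followed within $O(R)$ levels by one where $\|x_\beta\|\ge1/(2b)$. Let $M=\lceil\eps^{-8}D_1^4\rceil$, and call the first $M$ active levels \emph{early}. If there are $M$ of them, the product of their factors has modulus at most $\exp(-c\eps^7M/R)\le K^{-4}$. So the symbol of $T_a^\beta$ is determined to within $K^{-3}$ by which early levels have negative positions.

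Given $a$, start with the one-element clusters. As long as two clusters have early levels at the same position, unite the first such pair in some fixed order. Let $\pi(a)$ be the final partition. If $\beta'$ is a union of blocks of $\pi(a)$, then the symbol of $T_a^{\beta'}$ is within $K^{-3}$ of the product of the symbols of these blocks. To see this, compare the two products up to the first position where one of the blocks has its $M$th active level. Up to there, at most one block is active at each position, so the products differ by $O(mMK^{-4})$. If that position is negative, both symbols are $O(mMK^{-4})$.

As $a$ varies, the procedure produces at most $(mM)^{Cm}$ clusters. Its course, and the signs of the positions of the early levels, are therefore decided by comparing the linear forms with $(mM)^{Cm}$ thresholds. Add the thresholds obtained in the same way for each block of $\pi$. This gives at most $L$ boxes on which both symbols are constant to within $K^{-2}$. On an unlinked box, $\pi(a)$ refines $\pi$, so both symbols are within $mK^{-3}$ of that of $T_a^{\pi(a)}$.
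\end{proof}

Fix a point $a_V$ in each box $V$. Let $\Pi_V$ be the projection onto those frequencies whose partition contains $V$. Lemma \ref{symbol} gives
\begin{equation}\label{dec}
T_a=\sum_{V\ni a}T_{a_V}\Pi_V+\mathcal E_a,\qquad
T_a-T_a^\pi=\sum_{\substack{V\ni a\\ V\text{ linked}}}(T_{a_V}-T^\pi_{a_V})\Pi_V+\mathcal E'_a,
\end{equation}
where $\mathcal E_a,\mathcal E'_a$ have $L^2$ norm at most $K^{-2}$, and $\sum_V\|\Pi_Vg\|_2^2\le L\|g\|_2^2$. Hence
\begin{equation}\label{max2}
\big\|\max_a|T_ag|\big\|_2\le L\|g\|_2 ,
\end{equation}
and the same holds for the adjoints. For $m=1$, the proof also allows us to delete all factors below a fixed level. If in addition $\|T_a\|_{2\to r_0}\lesssim1$, then $\|\mathcal E_a\|_{2\to r}\le LK^{-1}$ by interpolation, so that
\begin{equation}\label{maxr}
\big\|\max_a|\mathcal E_ag|\big\|_r\le K^{-1/3}\|g\|_2,\qquad \big\|\max_a|T_ag|\big\|_r\le L\|g\|_2 .
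\end{equation}

\subsection{Localization in space}
We now need a version of Lemma \ref{symbol} at a point $x$ instead of a frequency $\xi$. It must hold for most $x$ with respect to weights that may be very concentrated. Let
\begin{equation}\label{Ta}
T_a=\prod_{s<0}P(b^s\bu(a))\prod_{s\text{ marked}}B(b^s\bu(a)),
\end{equation}
and write the first product as $\EE\tau_{Z_a}$.

\begin{lemma}\label{local}
For $t$ in a set of at most $K$ elements, let $a(t)\in A$ and $0\le h_t\le1$ satisfy
$$\|h_t\|_1\ge K^{-2},\qquad \EE\|(\tau_{Z_{a(t)}}-I)h_t\|_1\lesssim\eps^3\|h_t\|_1 .$$
Let $\nu$ be the measure $h_t(x)\,dx$ on pairs $(x,t)$. Fix $\pi$ and $G:\TT_\lambda\to\CC^2$ with $|G|\le2$. Then there are partitions $\mathcal J_x$ of $A$ into at most $K^{C/l^9}$ boxes, and a set of \emph{good} pairs whose complement has measure at most $\eps\|\nu\|$, such that the following holds. If $(x,t)$ and $(x,t')$ are good and $a(t),a(t')\in J\in\mathcal J_x$, then
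$$T_{a(t)}G(x)=T_{a(t')}G(x)+O(\eps).$$
If $J$ is unlinked, then also $T_{a(t)}G(x)=T^\pi_{a(t)}G(x)+O(\eps)$.
\end{lemma}

\begin{proof}
Let $H=\sum_th_t\le K$. Discard the set where $H<K^{-3}$, and divide the rest into $O(R)$ sets $W$ on which $H$ is constant up to a factor of $2$. Fix $W$.

Condition on the values $y$ of the digits $d$ at the marks. Then $T_a=\EE_yT_{a,y}$ and $T^\pi_a=\EE_yT^\pi_{a,y}$, where $T_{a,y}=\tau_{z}\EE\tau_{Z_a}$ for some $z=z(a,y)$. For each $y$, the estimates (\ref{dec}) and (\ref{max2}) apply to $T_{a,y}$. Thus
$$W_y=\Big\{\max_aT_{a,y}^*\one_W\ge\eps^3\Big\}\quad\text{satisfies}\quad |W_y|\le L|W| .$$
For $a=a(t)$, the almost invariance of $h_t$ gives
\begin{equation}\label{leak}
\int_Wh_t\,T_{a,y}\one_{W_y^c}\le\int_{W_y^c}(\tau_{-z}h_t)\,T_{a,y}^*\one_W+O(\eps^3)\|h_t\|_1\lesssim\eps^3\|h_t\|_1 .
\end{equation}

Let $F_y=\one_{W_y}(G,1)$, a function with values in $\CC^3$. Put $X_a=\EE_yT_{a,y}F_y$ and $X_a^\pi=\EE_yT^\pi_{a,y}F_y$. By positivity, if the last coordinate of $X_a(x)$ is $1-O(\eps)$, then $X_a(x)=(T_aG(x),1)+O(\eps)$. The same is true of $X_a^\pi$ and $T_a^\pi$. Averaging (\ref{dec}) over $y$, we get
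$$X_a=\sum_{V\ni a}\gamma_V+e_a,\qquad X_a-X_a^\pi=\sum_{V\ni a}\gamma'_V+e'_a .$$
Here $\gamma'_V=0$ for unlinked $V$, $\sum_V(\|\gamma_V\|_2^2+\|\gamma'_V\|_2^2)\le L|W|$, and $\|e_a\|_2+\|e'_a\|_2\le LK^{-2}|W|^{1/2}$.

Call $(x,t)$, $x\in W$, good if at $x$ the last coordinate of $X_{a(t)}$ is at least $1-\eps$, $\max_a(|e_a|+|e'_a|)\le\eps$, and $\sum_V(|\gamma_V|^2+|\gamma_V'|^2)\le L\eps^{-2}$. By (\ref{leak}), Chebyshev's inequality and the near constancy of $H$ on $W$, the other pairs have total measure at most $\eps\|\nu\|$.

If $x$ belongs to a good pair, at most $L$ boxes $V$ have $|\gamma_V(x)|+|\gamma'_V(x)|\ge\eps^2$. The remaining boxes contribute $O(\eps)$ to each sum. Choose $\mathcal J_x$ so that each member is contained in or disjoint from each of these $L$ boxes. This takes at most $L^{m^2}\le K^{C/l^9}$ boxes. The conclusions follow, since an unlinked box is not contained in a linked one.
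\end{proof}

\section{A counting estimate}\label{s:count}

\subsection{The band operators}
For a small constant $\kappa>0$, let
$$\Phi g(x)=\frac\kappa2\int g(x+y)e^{-\kappa|y|}\,dy,\qquad \Psi g(x)=\frac\kappa2\int g(x+y)e(-y)e^{-\kappa|y|}\,dy .$$
The symbol of $\Psi$ is $(1+4\pi^2\kappa^{-2}(\xi-1)^2)^{-1}$. Suppose that $(G,\bar G)$ is obtained by convolving $(\Psi g,\Phi|g|)$ with a probability measure. (A bar always denotes a positive majorant.) Then $|G|\le\bar G$ and
\begin{equation}\label{slow}
|G(x+y)-e(y)G(x)|,\ \ |\bar G(x+y)-\bar G(x)|\ \le\ (e^{\kappa|y|}-1)\bar G(x).
\end{equation}
We choose $\kappa$ small after $b$, and then a constant $c_1>0$ smaller still. Since $d$ is not constant, (\ref{slow}) gives
\begin{equation}\label{cancel}
|B(h)G|\le(1-c_1)B(h)\bar G\qquad\text{if } c_*/(2b)\le|h|\le2c_* .
\end{equation}

\subsection{Marking a finite set}\label{s:tree}
Let $\cB\subset\RR$ have at most $D$ elements, one of which is the \emph{root} $u$. We build a tree of \emph{classes}. Each class $\cC\subset\cB$ has a level $j_\cC$, a set of marks, and a nonempty set $\cP\subset\cC$ of \emph{pivots}. The first class is $\cB$, with level $-\infty$, no marks, and the single pivot $u$.

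Given $\cC$, call an integer \emph{separating} if it is within $1$ of $\lev(p-p')$ for two distinct pivots. For $v\in\cC\setminus\cP$ let $j(v)=\lev(\dist(v,\cP))$. A \emph{child} of $\cC$ consists of all such $v$ that have a given value $j=j(v)$ and lie in a given interval of the grid of mesh $c_*b^{-j-2}$. Its level is $j>j_\cC$. Its marks are those of $\cC$, the separating levels in $(j_\cC,j)$, and $j$ itself. We choose at most $D_1$ pivots in the child so that each interval without pivots contains at most a fraction $1/D_1$ of it.

The grid interval of a child contains no pivot of $\cC$, so there are at most $l^9+2$ generations. Every $v\in\cB$ is a pivot of exactly one class. Let $\tp(v)$ be the level of that class, and $\Sigma(v)$ its set of marks. Then $|\Sigma(v)|\lesssim l^9D_1^2$, and for $v\neq u$ the smallest mark is $\lev(v-u)$. The \emph{parent} of $v\ne u$ is a nearest pivot of the preceding class. It lies within $c_*b^{-\tp(v)}$ of $v$, and its marks are among those of $v$. We count $v$ among its own ancestors. Define
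$$S_v=\prod_{j\le\tp(v)}P(b^jv)\prod_{j\in\Sigma(v)}B(b^jv),\qquad S_u=I .$$

\subsection{Averages without cancellation}
The next lemma improves on the trivial bound, which would have the factor $D^m$.

\begin{lemma}\label{count}
Let $\cB_1,\dots,\cB_m$ be as above, with $m\le2l$, and let $|g|\le1$. For $\bv\in\prod\cB_i$ let $S_\bv=\prod_iS_{v_i}$ and
$$Q_\bv=\big\{x:\ S_\bv\Phi|g|(x)\ge\eps,\ \ |S_\bv\Psi g(x)|\ge(1-c_1)S_\bv\Phi|g|(x)\big\}.$$
Then $\sum_\bv|Q_\bv|\le K^{C/l^9}\|g\|_2^2$.
\end{lemma}

\begin{proof}
\emph{Paths.} For every index $i$ and level $j$, take independent random integers realizing the averages $B$ and $P$. We use the same ones for all $\bv$. Apply $S_{v_1}$ first, then $S_{v_2}$, and so on. Within each, apply the factors in increasing order of level, with $P$ before $B$. Reading the factors in the reverse order gives a random path from $x$ to an endpoint $z$. The conditional expectations of $\Psi g(z)$ and $\Phi|g|(z)$ along the path are martingales $G,\bar G$, bounded by $1$.

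Consider the part of the path belonging to $v=v_i$, and a level $j\le\tp(v)$. Let $G_{v,j},\bar G_{v,j}$ be the functions to which $P(b^jv)$ is applied, and let $x_{v,j}$ be the point at which the path evaluates the result. That factor changes these functions by at most $2\eps^7$. Call $j$ \emph{restless} if translating $x_{v,j}$ by some $kb^jv$, $|k|\le2d_*$, changes $G_{v,j}$ or $\bar G_{v,j}$ by at least $\eps^3$.

Let $d_j$ be the random integer for $B$ at this index and level. The \emph{test points} are $x_{v,j}+(k-d_j)b^jv$, where $k$ runs over the values of $d$. If $j$ is a mark, these are the points over which $B(b^jv)$ averages. Let $\imb(v,j)$ be the ratio of the largest to the smallest value of $\bar G_{v,j}$ at the test points. A mark is \emph{unbalanced} if $\imb(v,j)\ge2$. Call the path \emph{regular} if
\begin{itemize}
\item[(i)] $\bar G\ge\eps^2$ and $|G|\ge(1-10c_1)\bar G$ all along it;
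\item[(ii)] it has at most $C\log(1/\eps)$ unbalanced marks;
\item[(iii)] it has at most $\eps^{-15}$ restless levels.
\end{itemize}

Let $x\in Q_\bv$, and weight the paths by $\Phi|g|(z)/S_\bv\Phi|g|(x)\le1/\eps$. Under the weighted probability, $1/\bar G$ and $G/\bar G$ are martingales. For a suitable $|\omega|=1$, the nonnegative martingale $1-\operatorname{Re}(\omega G/\bar G)$ starts at most at $c_1$. So (i) fails with probability at most $\eps+1/10$. Next, $\bar G^{-1/2}\ge1$ is a supermartingale starting at most at $\eps^{-1/2}$. By strict concavity of the square root, its conditional mean falls by a factor $1-c$ at each step $B$ whose possible outcomes for $\bar G$ have ratio at least $3/2$. Given (i), this includes all unbalanced marks. So the probability that (i) holds and (ii) fails is at most $1/10$. Finally, under the unweighted probability, each restless level adds $\gtrsim\eps^{13}$ to the conditional variance of $(G,\bar G)$. So (iii) fails with weighted probability $O(\eps)$.

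It follows that the path is regular with unweighted probability at least $\eps/2$. A regular path ends in $\{\Phi|g|\ge\eps^2\}$, a set of measure at most $\eps^{-4}\|g\|_2^2$. For fixed $\bv$ and fixed random integers, $x\mapsto z$ is a translation. It therefore suffices to fix $z$ and the random integers, and to show that at most $K^{C/l^9}$ tuples $\bv$ have a regular path ending at $z$.

Fix $v_1,\dots,v_{i-1}$ as well. The part of the path belonging to the index $i$ then depends only on $v=v_i$. Call $v$ \emph{admissible} if this part satisfies (i)--(iii). We will show that
\begin{equation}\label{children}
\text{each class has at most $\eps^{-C}$ children containing admissible elements.}
\end{equation}
Then at most $D_1\eps^{-Cl^9}$ elements are admissible, and the product over $i\le2l$ is at most $K^{C/l^9}$.

\medskip
\emph{Comparing two elements.} Say that an admissible $v$ is \emph{calm} at $j$ if $G_{v,j}/\bar G_{v,j}$ varies by at most $c_*/(10b)$ over the test points. By (i), if $j$ is not restless, then $v$ is calm at $j$ and $\imb(v,j)\le2$. If $j$ is a mark and $\imb(v,j)\le10$, then $v$ is again calm at $j$, provided that $c_1$ is small. Indeed, by (i) there is then near equality in the triangle inequality for $B(b^jv)$, with terms of comparable size.

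Let $v,v'$ be admissible, with the same marks below $j$ and with $\delta=b^j|v-v'|\le8c_*$. Their total translations at levels below $j$ differ by $O(d_*\delta/b)$, and corresponding test points differ by $O(d_*\delta)$. In this paragraph the implicit constants are absolute. By (\ref{slow}),
\begin{equation}\label{cmp1}
\imb(v,j)\text{ and }\imb(v',j)\text{ agree up to a factor of }1.1 .
\end{equation}
Also by (\ref{slow}), the quotient $G/\bar G$ for $v'$ at the test point indexed by $k$ is that for $v$ multiplied by
$$e(x_{v',j}-x_{v,j})\,e\big((k-d_j)b^j(v'-v)\big),$$
up to an error $O(d_*\delta(\kappa+1/b))\le\delta/2$. For two distinct $k$ these multipliers differ by at least $4\delta$, while calm quotients have modulus close to $1$. Hence
\begin{equation}\label{cmp2}
\text{if also $\delta\ge c_*/(2b)$, then $v$ and $v'$ are not both calm at $j$.}
\end{equation}

\medskip
\emph{Proof of (\ref{children}).} Fix a class $\cC$ with pivots $\cP$. Say that a set of admissible elements of $\cC\setminus\cP$ has \emph{rank} at most $k$ if, for some $j_1$, all its pairs satisfy $\lev(v-v')>j_1$, and each element has at most $k$ unbalanced marks above $j_1$. Let $n(k)$ be the largest number of children that such a set can meet. Take a set of rank at most $k$, and let $v'$ be an element nearest to $\cP$. Any other element $v$ has $j(v)\le j(v')$, and has the same marks as $v'$ below $j(v)$.

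Suppose first that $|v-v'|\le8\dist(v,\cP)$. If $\dist(v',\cP)\ge\frac12\dist(v,\cP)$, then $j(v)\ge j(v')-1$. Otherwise $|v-v'|\ge\frac12\dist(v,\cP)$, so (\ref{cmp1}) and (\ref{cmp2}) apply at the level $j(v)$, which is a mark of $v$. If this level were not restless for $v'$, both elements would be calm there. So $j(v)$ takes at most $\eps^{-15}+2$ values. Since $|v-v'|\le8c_*b^{-j(v)}$, each value accounts for $O(1)$ children.

Suppose next that $|v-v'|>8\dist(v,\cP)$, and let $j=\lev(v-v')$. The pivots nearest to $v$ and $v'$ show that $j$ is separating. Also $j_\cC<j\le j(v)$, so $j$ is a mark of both elements. By (\ref{cmp1}) and (\ref{cmp2}), $\imb(v',j)>9$. List the levels that arise in this way as $j^{(1)}<j^{(2)}<\cdots$; they all exceed $j_1$. If $\lev(v-v')=j^{(h)}$, then $j^{(1)},\dots,j^{(h)}$ are marks of $v$, and they are unbalanced by (\ref{cmp1}). These $v$ can be divided into $O(1)$ sets of diameter at most $c_*b^{-j^{(h)}-1}$, each of rank at most $k-h$.

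Thus $n(k)\le C\eps^{-15}+C\sum_{k'<k}n(k')$, so $n(k)\le C^{k+1}\eps^{-15}$. By (ii), this proves (\ref{children}).
\end{proof}

\section{The estimate for a single band}\label{s:band}

In this section we work on $\TT_\lambda$ with $\lambda\ge1/4$, and $\cT\subset[\lambda,2\lambda]$ has at most $K$ elements. A set is \emph{$\delta$-structured} if it lies within distance $\delta$ of a union of at most $K^{C/l^3}$ families. Put
$$\theta=(1-c_1)^l,\qquad \bar\cA_t=\cA_t\Phi^N,\qquad \Ex_tg=\big(|\cA_t\Psi^Ng|-\theta\,\bar\cA_t|g|\big)_+ .$$
Let $\Lambda_0=\lceil4R/l^{19}\rceil$ and $\Lambda=3l^{10}\Lambda_0$, so that $b^{-\Lambda_0}\le\eps^4$ and $b^\Lambda\le K^{C/l^9}$.

\subsection{Choosing the next block of digits}
We first find a short list of tuples that approximate the given dilations, in such a way that no further tuple nearby improves the approximation for many of them. We write $a$ for $a(t)$.

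\begin{lemma}\label{dict}
Let $\bu\in\RR^m$, $m\le2l$, and let $a(t)\in\ZZ^m$ be given for $t\in\cT'\subset\cT$. There are sets $\cB_i\ni u_i$ of size at most $D$, integers $s(t)\le0$ and tuples $\bv^t\in\prod\cB_i$ with the following properties.

(a) $|t-\bv^t(a)|\le10m\,b^{-s(t)}$, and $s(t)\ge s$ whenever $s\le0$ and $|t-\bu(a)|\le b^{-s}$.

(b) For each $\bw\in\RR^m$, at most $D^{-1/2}|\cT'|$ elements $t$ satisfy
$$s(t)<0,\qquad|t-\bw(a)|\le b^{-s(t)-1},\qquad b^{a_i}|w_i-v_i^t|\le b^{\Lambda+1-s(t)}\ \text{ for all }i .$$
\end{lemma}

\begin{proof}
A \emph{scheme} consists of sets $\mathcal D_1,\dots,\mathcal D_m$, where $\mathcal D_i$ is made up of $(u_i,\infty)$ and finitely many pairs $(v,j)\in\RR\times\ZZ$. We call $j$ the depth of the pair. The \emph{cost} of the scheme is the finite sum
$$\sum_i\sum_{j\in\ZZ}\Big(b^j\,\Big|\bigcup_{(v,j')\in\mathcal D_i,\ j'\ge j}[v,v+b^{-j}]\Big|-1\Big).$$
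Let $s(t)$ be the largest $s\le0$ for which there are pairs $(v_i,j_i)\in\mathcal D_i$ with $j_i\ge s+a_i$ and $|t-\bv(a)|\le b^{-s}$. Put $\gamma=2|\cT'|/D$, and choose a scheme for which $\sum_ts(t)-\gamma\cdot\text{cost}$ is within $\gamma$ of its supremum.

Call $(v,j)\in\mathcal D_i$, $j<\infty$, a \emph{tip} if no deeper pair of $\mathcal D_i$ lies within $3b^{-j}$ of $v$. For each $i$ and $j$, select a maximal set of tips of depth $j$ that are more than $2b^{-j}$ apart. Suppose that $n$ tips are selected in all. For each selected tip $(v,j)$, lower by one the depth of the pairs of depth $j$ in its $\mathcal D_i$ that lie within $b^{-j}$ of $v$. Doing this simultaneously lowers the cost by at least $n$, and lowers each $s(t)$ by at most $1$. Hence $n\le D/2+1$.

Let $\cB_i$ consist of $u_i$ and the selected tips of $\mathcal D_i$. Passing to deeper and deeper pairs, we see that every $(v,j)\in\mathcal D_i$ is within $8b^{-j}$ of $\cB_i$. Define $\bv^t$ by moving each coordinate of a tuple that attains $s(t)$ to a nearest point of $\cB_i$. This gives (a).

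For (b), let $j_i$ be the largest value of $s(t)+a_i$ among the $t$ in question. Then $w_i$ is within $b^{\Lambda+2-j_i}$ of a pair of depth at least $j_i$. Adding the pairs $(w_i,j_i+1)$ therefore costs at most $m(\Lambda+6)$, and it raises $s(t)$ for all these $t$. So their number is at most $\gamma(m(\Lambda+6)+1)\le D^{-1/2}|\cT'|$.
\end{proof}

\subsection{The inductive argument}

\begin{proposition}\label{weighted}
Let $|g|\le1$, and let $\rho_t\ge0$ satisfy $\sum_{t\in\cT}\rho_t\le1$. There is an $\eps$-structured set $\cF\subset\cT$ with
$\sum_{t\notin\cF}\int(\Ex_tg)\rho_t\le\eps^{1/2}$.
\end{proposition}

\begin{proof}
Discard all $t$ with $\|\rho_t\|_1<K^{-2}$; they contribute at most $1/K$.

\medskip
\emph{Pieces.} A \emph{piece} $\fp$ consists of:
\begin{itemize}
\item a function $g_\fp$ with $|g_\fp|\le1$, and a nonempty set $\cT_\fp\subset\cT$;
\item a tuple $\bu$, parameters $a(t)$ for $t\in\cT_\fp$, and marks for its indices, which occupy distinct positions $s\le-2$ for each $t$;
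\item the number $n_\fp$ of unused factors $\Psi$, and a counter $k_\fp$ of cancellations.
\end{itemize}
For as long as a piece is being processed, we maintain that
\begin{equation}\label{inv}
|t-\bu(a)|\le b^{-s-2\Lambda}\quad\text{for every marked position }s .
\end{equation}
The factors that remain to be applied are
$$U_{\fp,t}=O_t\Psi^{n_\fp}\prod_{s<0\text{ unmarked}}B(b^st).$$
Define $\bar U_{\fp,t}$ in the same way with $\Phi$ in place of $\Psi$. The first piece has $g_\fp=g$, $\cT_\fp=\cT$, $m=1$, $u_1=a_1=0$, no marks, $n_\fp=N$ and $k_\fp=0$. We repeatedly replace a piece by several new ones. Up to small errors, this will preserve
\begin{equation}\label{keep}
\cA_t\Psi^Ng=\sum_{\fp:\,t\in\cT_\fp}U_{\fp,t}g_\fp,\qquad
\sum_{\fp:\,t\in\cT_\fp}(1-c_1)^{-k_\fp}\bar U_{\fp,t}|g_\fp|\le\bar\cA_t|g| .
\end{equation}
Errors are measured in $L^1(\rho_t\,dx)$ and summed over $t$.

If $a_{i'}-a_i$ is constant on a piece, we can \emph{fuse} $i'$ into $i$. This means replacing $u_i$ by $u_i+b^{a_{i'}-a_i}u_{i'}$, transferring the marks of $i'$ to $i$, and deleting $i'$. Neither $\bu(a)$ nor the marked positions change.

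\medskip
\emph{The basic move.} Suppose that, for $t$ in some $\cT'\subset\cT_\fp$, we have a new tuple $\bv$ and integers $s_1=s_1(t)\le-1$ with $|t-\bv(a)|\le\eps^3b^{-s_1}$. Suppose also that we have new marks, occupying distinct unmarked positions below $s_1$. Let $T$ be the operator (\ref{Ta}) for $\bv$, the new marks and the parameter $a(t)+(s_1,\dots,s_1)$. Thus $T$ consists of factors at the positions below $s_1$. Let $U'_t,\bar U_t'$ be $U_{\fp,t},\bar U_{\fp,t}$ without the newly marked factors $B$, and with $n_\fp$ reduced by one. Then
$$U_{\fp,t}g_\fp=U_t'T\Psi g_\fp,\qquad \bar U_{\fp,t}|g_\fp|=\bar U'_tT\Phi|g_\fp| ,$$
up to errors $O(\eps^3)\|\rho_t\|_1$. Indeed, Lemma \ref{outer}(b) lets us insert the factors $P(b^st)$, $s<s_1$. Replacing $t$ by $\bv(a)$ then changes the translations by $O(\eps^3)$, and $\Psi g_\fp$, $\Phi|g_\fp|$ are $C$-Lipschitz.

The operator $\bar U'_t$ will always contain $O_t$ and a factor $\Phi$. For the same reasons, then, $h_t=(\bar U'_t)^*\rho_t$ satisfies the hypotheses of Lemma \ref{local}. Apply that lemma with $G=(\Psi g_\fp,\Phi|g_\fp|)$ and a partition $\pi$ to be specified. For each box $J$, define $g_J(x)$ as follows. If $J\in\mathcal J_x$ and some good pair $(x,t)$ has its parameter in $J$, let $g_J(x)=T\Psi g_\fp(x)$ for the smallest such $t$. Otherwise let $g_J(x)=0$. The new pieces have the functions $g_J$, the sets of $t\in\cT'$ with parameter in $J$, the tuple $\bv$, and the old and new marks together.

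For each $(x,t)$, at most one new piece containing $t$ is nonzero at $x$. At a good pair its value is $T\Psi g_\fp(x)+O(\eps)$. So the move preserves (\ref{keep}) up to $O(\eps)\sum_{t\in\cT'}\|\rho_t\|_1$, times the weight $(1-c_1)^{-k_\fp}$. This remains true if we raise the counter by one on a part of $g_J$ where $J$ is unlinked and
\begin{equation}\label{gain}
|T^\pi\Psi g_\fp|\le(1-c_1)T^\pi\Phi|g_\fp|+O(\eps)
\end{equation}
for all parameters. Finally, by Lemma \ref{local} and (\ref{max2}),
\begin{equation}\label{energy}
\sum_J|g_J|^2\le K^{C/l^9},\qquad \sum_J\|g_J\|_2^2\le K^{C/l^9}\|g_\fp\|_2^2 .
\end{equation}
We call a sum of squared $L^2$ norms of pieces their \emph{energy}.

\medskip
\emph{One round.} A piece with $k_\fp\ge l$ is \emph{stopped}. Other pieces will be declared \emph{finished} below. Let $\fp$ be neither. Apply Lemma \ref{dict} to $\cT_\fp$, and mark each $\cB_i$ as in Section \ref{s:tree}, with root $u_i$. We sort the elements $t$ as follows.

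\smallskip
(1) If $s(t)=0$, then $|t-\bv^t(a)|\lesssim l$, and we finish $t$. This means that we round this difference to a multiple of $\eps$, and append it to the tuple as a new coordinate with parameter $0$. Grouping by the resulting tuple gives at most $D^{3l}$ finished pieces. They keep the function $g_\fp$ and the old marks.

\smallskip
(2) Otherwise, suppose that for some $i\ne i'$, two levels in $\Sigma(v_i^t)$ and $\Sigma(v_{i'}^t)$ have positions at most $l$ apart. There are at most $D^3$ possibilities for $(i,i',a_i-a_{i'})$. We group these $t$ accordingly, keep $g_\fp$, $\bu$ and the old marks, and fuse the two indices.

\smallskip
(3) For the remaining $t$, the levels in the sets $\Sigma(v_i^t)$ have distinct positions. These positions lie above the last marked position $s_0$, if there is one. To see this, note that $s(t)\ge s_0+2\Lambda$ by (\ref{inv}) and Lemma \ref{dict}(a). So the numbers $y_i=b^{a_i}(v_i^t-u_i)$ have sum $O(mb^{-s_0-2\Lambda})$. The smallest level in $\Sigma(v_i^t)$ has position $\lev(y_i)$. If some $\lev(y_i)\le s_0$, the largest $|y_i|$ would be at most $2m$ times the second largest, and we would be in case (2).

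The levels $\tp(v)$ of the ancestors $v$ of all the $v_i^t$ occupy fewer than $3l^{10}$ positions. Choose an interval $[s',s'+\Lambda_0)\subset[s(t)-\Lambda,s(t))$ containing none of them. Let $v_i$ be the nearest ancestor of $v_i^t$ with $\tp(v_i)-a_i<s'$. Then
\begin{equation}\label{trunc}
b^{a_i}|v_i-v_i^t|\le b^{-s'-\Lambda_0},\qquad|t-\bv(a)|\le\eps^3b^{-s'} .
\end{equation}
Let $s_*=\lev(t-\bv(a))\ge s'$. If $s_*\ge-1$, we finish $t$ as in (1), using $\bv$. We group the other $t$ by the tuple $\bv$ and make two moves.

\smallskip
\emph{First move.} Use the tuple $\bv$, the marks $\Sigma(v_i)$, $s_1=s'$, and the partition $\pi$ into single indices. Then
$$T^\pi=P_t'S_\bv,\qquad P'_t=\prod_i\ \prod_{\tp(v_i)<j<s'+a_i}P(b^jv_i).$$
Let $Q_\bv$ be as in Lemma \ref{count} for $g_\fp$, and let $Q_\bv^*=\{\max_tP'_t\one_{Q_\bv}\ge\eps\}$. Applying (\ref{max2}) to each index in turn gives $|Q_\bv^*|\le L^m|Q_\bv|$. Outside $Q_\bv^*$, inequality (\ref{gain}) holds. We obtain three kinds of pieces:
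\begin{itemize}
\item $g_J$ with $J$ linked. We will fuse a linked pair of indices at the end of the round.
\item $g_J\one_{(Q_\bv^*)^c}$ with $J$ unlinked. We raise the counter.
\item $g_J\one_{Q_\bv^*}$ with $J$ unlinked. We call these pieces \emph{cheap}.
\end{itemize}
By (\ref{energy}) and Lemma \ref{count}, the cheap pieces for \emph{all} $\bv$ together have energy at most $K^{C/l^9}\|g_\fp\|_2^2$. The others have energy at most $D^{3l}\|g_\fp\|_2^2$.

\smallskip
\emph{Second move.} In each of these pieces, append an index $m+1$ with $a_{m+1}=-s_*$. Let $v_{m+1}$ be $b^{s_*}(t-\bv(a))$ rounded to a multiple of $b^{-2\Lambda}$, and group the $t$ by its at most $K^{C/l^9}$ values. Make the basic move with $s_1=s_*+1$ and $\pi=\{\{1,\dots,m\},\{m+1\}\}$. The only new mark is the level $0$ of the new index. Its position $s_*$ is above all marked positions, so (\ref{inv}) is restored.

Now $T^\pi$ contains the factor $B(v_{m+1})$, so (\ref{gain}) holds everywhere by (\ref{cancel}). On unlinked boxes we raise the counter and keep the new index. On linked boxes we \emph{absorb} the new index, by fusing it into an old one. The resulting tuple $\bw\in\RR^m$ is the same for all $t$ in the new piece. By (\ref{trunc}) and $s_*\ge s'\ge s(t)-\Lambda$, all these $t$ satisfy the conditions in Lemma \ref{dict}(b). So after an absorption the piece has at most $D^{-1/2}|\cT_\fp|$ elements. This ends the round.

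\medskip
\emph{Counting.} Follow a chain of successive pieces. The counter never exceeds $l+1$. Before finishing, a new index is kept only when the counter rises, so there are at most $l+1$ fusions other than absorptions. There are at most $2l^5$ absorptions, since $D^{l^5}=K$. Hence each chain is stopped or finished within $3l^5$ rounds. We always have $m\le l+4$ and $n_\fp\ge1$.

At most $2l+3$ rounds in a chain do not pass through a cheap piece. These multiply the energy by at most $D^{4l}$, and the others by at most $K^{C/l^9}$. Summing over the possible sequences of these two kinds of rounds, we get
\begin{equation}\label{total}
\sum_{\fp\text{ finished}}\|g_\fp\|_2^2\le 2^{4l^5}K^{Cl^5/l^9}D^{4l(2l+3)}\le K^{C/l^3}.
\end{equation}
Each $t$ belongs to at most $R^{Cl^7}\le\eps^{-1/10}$ pieces in all, and the weights in (\ref{keep}) are at most $\eps^{-1/10}$. So (\ref{keep}) holds at the end with total error $O(\eps^{4/5})$. Up to this error, the stopped pieces contribute at most $\theta\bar\cA_t|g|$ to $|\cA_t\Psi^Ng|$.

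For a finished piece, $|t-\bu(a)|\le\eps$, so $U_{\fp,t}g_\fp=U_{\fp,\bu(a)}g_\fp+O(\eps)$. By Lemma \ref{outer}(a), we may apply (\ref{maxr}) to $U_{\fp,\bu(a)}$. Summing over the finished pieces with $\|g_\fp\|_2\le\delta$ and using (\ref{total}),
$$\sum_\fp\big\|\max_a|U_{\fp,\bu(a)}g_\fp|\big\|_r^r\le K^{C/l^3}\delta^{r-2}\le\eps^r$$
for a suitable $\delta=K^{-C'/l^3}$. These pieces therefore contribute $O(\eps^{9/10})$. By (\ref{total}), there are at most $K^{C/l^3}$ other finished pieces. Let $\cF$ be the union of their sets $\cT_\fp$.
\end{proof}

\subsection{General functions}
To sum over bands, we need errors proportional to $\|g\|_2$. Let $\sigma=1+l^{-2}$ and $\eta=K^{-1/l^{22}}$.

\begin{proposition}\label{band}
For each $g\in L^2(\TT_\lambda)$ there are an $\eps$-structured set $\cF$ and a function $G$ with $\|G\|_2\le\eta\|g\|_2$ such that
$$\Ex_tg\le\eta\,(\bar\cA_t|g|^\sigma)^{1/\sigma}+G\qquad\text{for all }t\in\cT\setminus\cF .$$
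\end{proposition}

\begin{proof}
\emph{Step 1.} If $|g|\le1$, there is an $\eps$-structured $\cF$ with
\begin{equation}\label{abs}
\Big|\Big\{\max_{t\notin\cF}\Ex_tg>\eps^{1/4}\Big\}\Big|\le\eps^{1/5}.
\end{equation}
Start with $\cF=\emptyset$. Let $(\rho_t(x))_t$ be the uniform distribution on the set of $t\notin\cF$ with $\Ex_tg(x)>\eps^{1/4}$, or zero if there are none. Enlarge $\cF$ by the set from Proposition \ref{weighted}. This at least halves the number of such $t$, for all $x$ outside a set of measure $2\eps^{1/4}$. Repeating $\lceil2R\rceil$ times gives (\ref{abs}).

\smallskip
\emph{Step 2.} If $|g|\le\one_Y$ with $|Y|>0$, there is an $\eps$-structured $\cF$ such that
\begin{equation}\label{rel}
\Omega=\Big\{\max_{t\notin\cF}\Ex_tg>\eps^{1/30}\Big\}\quad\text{satisfies}\quad|\Omega|\le3\eps^{1/10}|Y| .
\end{equation}
Take $n=\lceil\eps^{1/10}/|Y|\rceil$ independent uniform points $y_i$. Let $\tilde g(x)=g(x-y_i)$ for the first $i$ with $x-y_i\in Y$, and $\tilde g(x)=0$ if there is none. Let $\tilde\cF\subset\cT$ satisfy (\ref{abs}) for $\tilde g$. By translation invariance we can choose it as a function of the differences $y_i-y_1$, so that it is independent of each single $y_i$. Let $\cF$ be the set of $t$ that belong to $\tilde\cF$ with probability at least $1/2$. It is covered by $\lceil2R\rceil$ suitable realizations of $\tilde\cF$, so it is $\eps$-structured.

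Take $\Omega'\subset\Omega$ with $n|\Omega'|=\min(n|\Omega|,1/10)$. Fix $x\in\Omega'$ and $t\notin\cF$ with $\Ex_tg(x)>\eps^{1/30}$, and condition on $y_i$. The mean of $\bar\cA_t|\tilde g-\tau_{-y_i}g|(x+y_i)$ is at most $2(n-1)|Y|\le2\eps^{1/10}$. So with probability at least $1/3$, this quantity is at most $\eps^{1/20}$, we have $t\notin\tilde\cF$, and $x+y_i$ lies in no other translate $\Omega'+y_{i'}$. In that event $x+y_i$ belongs to the set in (\ref{abs}) for $\tilde g$. Hence $n|\Omega'|/3\le\eps^{1/5}$, which gives (\ref{rel}).

\smallskip
\emph{Step 3.} Let $\|g\|_2=1$. The part of $g$ where $|g|<1/K$ contributes at most $1/K$. The part where $|g|>K^C$ has $L^{r_0'}$ norm at most $K^{-2}$. By the dual of Lemma \ref{outer}(a), its maximal function has $L^2$ norm $O(1/K)$. Split the rest into $O(R)$ functions $g\one_{Y_k}$, where $|g|\sim2^k$ on $Y_k$. Let $\cF$ be the union of their sets from Step 2, and let $\Omega_k$ be their exceptional sets. For $t\notin\cF$, the contribution of these functions to $\Ex_tg$ is
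$$\lesssim\sum_k2^k\min(\eps^{1/30},\bar\cA_t\one_{Y_k})+\sum_k2^k\one_{\Omega_k}.$$
The first sum is $\lesssim R\,\eps^{1/(60l^2)}(\bar\cA_t|g|^\sigma)^{1/\sigma}$. The second has $L^2$ norm $O(R\eps^{1/20})$.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:end}

\subsection{Summing the bands}
We return to $\TT$. Let $\Gamma_n$, $n\ge0$, have symbol $\chi(2^{-n}\xi)$, where $\chi\in C_c^\infty(-1,1)$ equals $1$ on $[-\frac12,\frac12]$. Thus $\Gamma_0f$ is constant. Let $\Delta_n=\Gamma_n-\Gamma_{n-1}$. Define $\bM(p,K)\geq 1$ to be the best constant such that
$$\Big\|\max_\alpha|\cA_{t_\alpha}\Gamma_{n_\alpha}f|\Big\|_2\le\bM(p,K)\|f\|_p$$
for all sets of at most $K$ pairs $(t_\alpha,n_\alpha)$ with $t_\alpha\in[1,2]$.

We use two standard facts. First, by the Littlewood--Paley and Fefferman--Stein inequalities \cite[Sections 5.6 and 6.1]{Gr}, for $p\ge2$,
\begin{equation}\label{FS}
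\|F\|_p\le p^C\|f\|_p,\qquad\text{where }F_n=M_{HL}\Delta_nf,\quad F=\Big(\sum_nF_n^2\Big)^{1/2}.
\end{equation}
Second, if $q\ge2$ and $f_{\alpha,n}$ has frequencies in $2^{n-2}\le|\xi|\le2^n$, then
\begin{equation}\label{VV}
\Big\|\sum_nf_{\alpha,n}\Big\|_{L^2(\ell^q_\alpha)}\le q^C\Big\|\Big(\sum_n|f_{\alpha,n}|^2\Big)^{1/2}\Big\|_{L^2(\ell^q_\alpha)} .
\end{equation}
Indeed, write the sum as $\sum_n\tilde\Delta_nf_{\alpha,n}$ with slightly wider cutoffs. This operator maps $L^q(\ell^q(\ell^2))$ to $L^q(\ell^q)$ with norm at most $q^C$, by the scalar theory. Its kernel satisfies H\"ormander's condition uniformly in $q$, so the theorem of Benedek, Calder\'on and Panzone \cite{BCP} gives (\ref{VV}).

\begin{proposition}\label{rec}
If $l\ge l_0$, $\log K\ge l^{30}$ and $4\le p\le l^{33}$, then
$$\bM(p,K)\le(1+l^{-3})K^{1/l^{40}}\Big[\bM(p,K^{1/2})+K^{-1/l^{23}}\bM(p/\sigma,K)\Big].$$
\end{proposition}

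\begin{proof}
Let $q=l^{40}$. Define $\mathbf N$ like $\bM(p,K)$, with the $\ell^q$ norm in $\alpha$ in place of the maximum. Then $\bM(p,K)\le\mathbf N<\infty$. Both constants also control the operators without the truncations $\Gamma_n$. Fix the pairs, and a trigonometric polynomial $f$ with $\|f\|_p=1$. Let $e_n=\|\Delta_nf\|_2^2$, so that $\sum e_n\lesssim1$. We ignore the $n$ with $e_n=0$.

\smallskip
\emph{One dyadic band.} Split $\Delta_nf$ smoothly into $O(N)$ terms, each with frequencies in $|\xi/\lambda\mp1|\le1/N$ for some $\lambda\sim2^n$. Rescale such a term by $\lambda$, and conjugate it if its frequencies are negative. It is then $\Psi^Ng$, where $g$ is obtained by dividing by the symbol of $\Psi^N$. On this interval the reciprocal of that symbol has $k$th derivative $O_k(N^k)$. Hence $\|g\|_2^2\lesssim e_n$ and, in the original variable, $|g(x+y)|\lesssim(1+2^n|y|)^4F_n(x)$. It follows that $(\Phi^N|g|^\sigma)^{1/\sigma}\le l^CF_n$. Proposition \ref{band} now gives a $C\eps2^{-n}$-structured set $\cF_n\subset\{t_\alpha\}$ such that, for the dilations $t\notin\cF_n$,
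\begin{equation}\label{minor}
|\cA_t\Delta_nf|\le l^C\big(\theta\cA_tF_n+\eta(\cA_tF_n^\sigma)^{1/\sigma}+G_n\big),\qquad\|G_n\|_2^2\le\eta^2e_n .
\end{equation}
If $t\in\cF_n$ is close to the point $\bu(a)$ of a family, then $|\cA_t\Delta_nf|\lesssim\cA_{\bu(a)}F_n$. So by (\ref{maxr}),
$$H_n=\max_{t\in\cF_n}|\cA_t\Delta_nf|\quad\text{satisfies}\quad\|H_n\|_r\le K^{C/l^3}e_n^{1/2}.$$

\smallskip
\emph{Selecting a few bands.} Let $I_\alpha=\{n\le n_\alpha:t_\alpha\in\cF_n\}$, and give $n$ the weight $e_n$. Let $\delta=K^{-C'/l^3}$ with $C'$ large. Whenever $I_\alpha$ has weight greater than $\delta$, consider its shortest final segment of weight greater than $\delta$. Random sampling gives a set $I$ of $O(R/\delta)$ integers meeting all these segments. Let $n'_\alpha$ be the largest element of $I\cap I_\alpha$, or $0$ if there is none. Then $I'_\alpha=\{n\in I_\alpha:n>n_\alpha'\}$ has weight at most $\delta$. By H\"older's inequality,
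$$\max_\alpha\Big(\sum_{n\in I'_\alpha}H_n^2\Big)^{1/2}\le\delta^{\frac12-\frac1r}\Big(\sum_ne_n^{1-r/2}H_n^r\Big)^{1/r},$$
and the right side has $L^2$ norm at most $\eta$. For the other $n\in(n_\alpha',n_\alpha]$, we sum (\ref{minor}) in $\ell^2$ by Minkowski's inequality. Using (\ref{VV}) and (\ref{FS}), we obtain
\begin{equation}\label{high}
\big\|\cA_{t_\alpha}(\Gamma_{n_\alpha}-\Gamma_{n'_\alpha})f\big\|_{L^2(\ell^q)}\le l^C\theta\,\mathbf N+l^C\eta K^{1/q}\bM(p/\sigma,K).
\end{equation}

\smallskip
\emph{Selecting a few dilations.} All $\alpha$ with $n'_\alpha=0$ give the same function $\cA_{t_\alpha}\Gamma_0f$. Divide the others into $K^{C/l^3}$ groups, according to $n=n'_\alpha\in I$ and a family with a point $\bu(a)$ within $C\eps2^{-n}$ of $t_\alpha$. By (\ref{dec}),
$$\cA_{t_\alpha}\Gamma_nf=\sum_{V\ni a}\cA_{\bu(a_V)}\Pi_V\Gamma_nf+\mathcal E_a\Gamma_nf+O(\eps\,\cA_{t_\alpha}M_{HL}f).$$
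By (\ref{maxr}), the maximum over all $\alpha$ of the last two terms has $L^2$ norm $O(\eps\,\bM(p,K))$.

Call $V$ small if $\|\Pi_V\Gamma_nf\|_2\le\delta_1=K^{-C''/l^3}$. By Lemma \ref{outer}(a), the sum of $\|\cA_{\bu(a_V)}\Pi_V\Gamma_nf\|_r^r$ over all groups and all small boxes is at most $K^{C/l^3}\delta_1^{r-2}$. Each $a$ lies in at most $L$ boxes. So for large $C''$, the maximum over $\alpha$ of the contribution of the small boxes has $L^2$ norm at most $\eta$.

Each group has at most $L\delta_1^{-2}$ other boxes. They cut it into at most $(L\delta_1^{-2})^{m^2}\le K^{C/l}$ classes, according to which of them contain $a$. Choose one $\alpha$ from each class of each group. This makes at most $K^{C/l}\le K^{1/2}$ pairs in all, and therefore
\begin{equation}\label{low}
\Big\|\max_\alpha|\cA_{t_\alpha}\Gamma_{n'_\alpha}f|\Big\|_2\le\bM(p,K^{1/2})+C\eta\,\bM(p,K).
\end{equation}

Since $\bM(p,K)\le\bM(p/\sigma,K)$, the estimates (\ref{high}) and (\ref{low}) give
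$$\mathbf N\le l^C\theta\,\mathbf N+K^{1/q}\big[\bM(p,K^{1/2})+l^C\eta\,\bM(p/\sigma,K)\big].$$
For large $l_0$ we have $l^C\theta\le l^{-4}$ and $l^C\eta\le K^{-1/l^{23}}$. Moving the first term to the left completes the proof.
\end{proof}

\subsection{Conclusion of the proof}
Let $p_{l_0}=l_0^{32}$ and $p_{l+1}=(1+l^{-2})p_l$. Then $p_l\le p_0:=2l_0^{32}$ for all $l\ge l_0$. We claim that
\begin{equation}\label{claim}
\bM(p_l,K)\le C_lK^{1/l^{32}}\quad\text{for all }K\ge1,\qquad\text{where }C_{l+1}=e^{1/l^2}C_l .
\end{equation}
For $l=l_0$ this is the trivial bound $\bM(p,K)\lesssim K^{1/p}$.

Assume (\ref{claim}) for $l$. If $\log K<l^{30}$, then $\bM(p_{l+1},K)\le\bM(p_l,K)\le C_{l+1}$. For larger $K$, we may assume by induction that the claim for $l+1$ holds at $K^{1/2}$. We have $K^{-1/l^{23}}K^{1/l^{32}}\le l^{-3}$, so Proposition \ref{rec} gives
$$\bM(p_{l+1},K)\le(1+l^{-3})^2\,C_{l+1}\,K^{l^{-40}+\frac12(l+1)^{-32}}\le C_{l+1}K^{(l+1)^{-32}}.$$
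The last step holds because $K^{\frac12(l+1)^{-32}-l^{-40}}\ge1+\frac13l^{-2}$. This proves (\ref{claim}).

The constants $C_l$ are bounded. Letting $l\to\infty$ with $K$ fixed, we find that $\bM(p_0,K)\lesssim1$ uniformly in $K$. Theorem \ref{main} follows from Lemma \ref{circle}. \qed

\end{document}
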